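# Indecomposable Characters of Unitary Groups of C\*-Algebras are Products of Traces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the indecomposable continuous characters of the connected unitary group of an arbitrary unital C\*-algebra. Each is a finite product of a determinant, extremal traces, their conjugates, and irreducible characters coming from matrix quotients. Enomoto and Izumi proved such a classification for simple AF algebras and for II₁ factors. We need no projections, simplicity or regularity, so the Jiang–Su algebra and the reduced C\*-algebras of free groups are covered. The proof extends the generator of a character to the bidual by a Grothendieck-type inequality, and then obtains a power series from Bernstein's theorem on non-negative higher-order differences.

## 1 Introduction

The irreducible representations of an infinite-dimensional group are usually beyond classification. Its *characters* are more tractable: the indecomposable ones correspond to representations generating a finite factor, and they can sometimes be listed. Thoma [21] did this for the infinite symmetric group, and Voiculescu [22] began the study of $U(\infty)$. Recently, Dudko and Medynets [5] classified the characters of full groups of Cantor minimal systems in terms of finite products of invariant measures.

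For the unitary group of a C\*-algebra, traces should play the role of invariant measures. Beltiţă and Neeb [3] developed a Schur–Weyl theory for norm-continuous representations, but the representation attached to a character is a priori only strongly continuous. The closest earlier work is that of Enomoto and Izumi [6]. They determined the indecomposable characters for several classes of algebras with many projections, including unital simple AF algebras, and II₁ factors with the strong topology. In the unital case their answer is a product of traces and conjugate traces, up to a determinant. Their method approximates by finite-dimensional unitary groups. To our knowledge the problem has remained open for general C\*-algebras, and even for the Jiang–Su algebra or $C^*_r(\mathbb F_2)$, which have no non-trivial projections.

We solve it for every unital C\*-algebra, using an idea from the semantics of probabilistic programs. Crubillé [4], building on McMillan [15], showed that a stable function between discrete cones is a power series. Non-negativity of the higher-order differences gives Taylor coefficients as limits along partitions. Bernstein's theorem removes the remainder on the open unit ball, and continuity reaches the boundary. We attach a stable function to a character and follow these three steps. Its Taylor series counts the traces that occur in the character.

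The differences of this function are indexed by projections, which the algebra may lack. We therefore first pass to the bidual, by a variant of the non-commutative Grothendieck inequality of Pisier [18] and Haagerup [9] for maps with values in unbounded operators.

In short, we classify the continuous finite factor representations of connected unitary groups of C\*-algebras. A consequence is that all of them are norm-continuous.

## 2 Characters of Unitary Groups: an Overview

Throughout, $A$ is a unital C\*-algebra and $U(A)$ is its unitary group with the norm topology. The identity component $U_0(A)$ consists of the finite products of exponentials $e^{ix}$ with $x$ in the self-adjoint part $A_{sa}$.

A *character* of a topological group $G$ is a continuous, positive definite, conjugation-invariant function $\chi$ with $\chi(1)=1$. It is *indecomposable* if it is an extreme point of the set of characters. By the GNS construction, $\chi=\tau\circ\pi$, where $\pi$ is a strongly continuous unitary representation generating a von Neumann algebra $M$, and $\tau$ is a faithful normal tracial state. The triple $(M,\tau,\pi)$ is unique up to isomorphism, and $\chi$ is indecomposable exactly when $M$ is a factor (see [2]).

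There are three evident sources of characters of $U_0(A)$. The first is continuous homomorphisms to the circle $\mathbb T$, which we call *determinants*. The second is finite-dimensional representations of $A$, and the third is tracial states. We write $\operatorname{tr}$ for the normalized matrix trace.

**Definition 1.** A *monomial* is a function on $U(A)$ of the form
$$
\chi_0(u)=\prod_{k=1}^{r}\operatorname{tr}V_k(\rho_k(u))\;\prod_{j=1}^{s}\sigma_j(u)^{p_j}\,\overline{\sigma_j(u)}^{\,q_j},\qquad r,s,p_j,q_j\in\{0,1,2,\dots\}.
$$
Here the $\rho_k:A\to M_{n_k}(\mathbb C)$ are pairwise inequivalent irreducible representations, and $V_k$ is an irreducible unitary representation of $U(n_k)$. The $\sigma_j$ are distinct extremal tracial states whose GNS factors $R_j$ are of type II₁.

A monomial is the character of the norm-continuous representation
$$
\pi_0(u)=\bigotimes_k V_k(\rho_k(u))\otimes\bigotimes_j\big(u^{\otimes p_j}\otimes\bar u^{\otimes q_j}\big),
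$$
where $u$ is viewed in $R_j$ and $\bar u$ in the conjugate algebra $\overline{R_j}$. We will prove that *the indecomposable characters of $U_0(A)$ are exactly the products of a determinant and a monomial* (Theorem 23).

An example shows where power series come in. If $\chi=\sigma^p\bar\sigma^q$ and $P$ is a projection of trace $t$, then
$$
\chi(e^{i\theta P})=(1-t+te^{i\theta})^p(1-t+te^{-i\theta})^q .
$$
Throw $p$ positive and $q$ negative unit charges independently into $[0,1]$. The expression above is the characteristic function of the total charge of a set of measure $t$. The probability that there is no charge outside that set is $t^{p+q}$.

For an unknown character, we will define this last probability before knowing that the charges are finite in number. Its higher-order differences are again probabilities, so Bernstein's theorem applies. Section 3 produces the projections needed for this argument, Section 4 carries it out, and Section 5 returns to $A$.

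## 3 Characters and their Generators

In this section $G$ is either $U_0(A)$ or $U(A)$, and $\chi=\tau\circ\pi$ is an indecomposable character of $G$, with GNS factor $M$.

### 3.1 Affiliated operators

Let $L^0(M)$ be the $*$-algebra of closed densely defined operators affiliated with $M$. For $y\in L^0(M)$, put
$$
d_y(\lambda)=\tau\big(1_{(\lambda,\infty)}(|y|)\big),\qquad \mu_t(y)=\inf\{\lambda\ge0: d_y(\lambda)\le t\}.
$$
We use the following standard facts [1, 7, 16].

- $L^0(M)$ is a complete metrizable topological $*$-algebra for *convergence in measure*, in which $y_n\to0$ means $d_{y_n}(\lambda)\to0$ for all $\lambda>0$.
- We have $d_{y^*}=d_y$ and $d_{y+y'}(\lambda+\lambda')\le d_y(\lambda)+d_{y'}(\lambda')$. Also $\mu_{s+t}(y+y')\le\mu_s(y)+\mu_t(y')$ and $\mu_t(ayb)\le\|a\|\|b\|\mu_t(y)$.
- If $y_n\to y$, then $\mu_t(y_n)\to\mu_t(y)$ for almost every $t$. If the $y_n$ are self-adjoint, then also $\|e^{iy_n}-e^{iy}\|_2\to0$, where $\|y\|_2^2=\tau(y^*y)$.
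- The sum of two self-adjoint elements is essentially self-adjoint on the intersection of their domains, so Trotter's product formula holds.

A trace-preserving group action on $M$ is *ergodic* if it fixes only the scalars.

**Lemma 2.** For an ergodic action and $y\in M$, the scalar $\tau(y)$ lies in the $\|\cdot\|_2$-closed convex hull of the orbit of $y$.

*Proof.* The hull is contained in $M$. Its unique element of least $\|\cdot\|_2$-norm is fixed and has trace $\tau(y)$. ∎

### 3.2 The generator of a character

For $x\in A_{sa}$, Stone's theorem defines a self-adjoint $H(x)\in L^0(M)$ by $\pi(e^{itx})=e^{itH(x)}$. Trotter's formula, applied in $A$ and in $M$, shows that $H$ is additive. We extend it to a complex-linear $*$-preserving map $H:A\to L^0(M)$. Clearly
$$
\pi(u)H(y)\pi(u)^*=H(uyu^*)\qquad(u\in G,\ y\in A).\tag{1}
$$
The next estimate is modelled on Stein's maximal principle [20].

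**Lemma 3.** There is $C>0$ such that $d_{H(x)}(\lambda)\le C\|x\|/\lambda$ for all $x\in A$ and $\lambda>0$. Hence $\mu_t(H(x))\le C\|x\|/t$.

*Proof.* Choose $\delta>0$ such that $\operatorname{Re}\chi(u)\ge\frac12$ whenever $\|u-1\|\le\delta$. Let $x\in A_{sa}$ with $0<\|x\|\le\delta$, and put $m=\lfloor\delta/\|x\|\rfloor$ and $\xi=\chi(e^{ix})$.

Conjugation by $\pi(G)$ is ergodic. By Lemma 2, $\chi(g)\chi(h)$ lies in the closed convex hull of the numbers $\chi(gkhk^{-1})$, $k\in G$. By induction, $\xi^j$ lies in the closed convex hull of the values of $\chi$ on products of $j$ conjugates of $e^{ix}$. Such products are within $j\|x\|$ of $1$, so $\operatorname{Re}\xi^j\ge\frac12$ for all $j\le m$.

This forces $|\xi|\ge2^{-1/m}$ and $|\arg\xi|\le\pi/(3m)$, and so $|1-\xi|\le2/m$. Thus $|1-\chi(e^{ix})|\le C_0\|x\|$ with $C_0=4/\delta$. This bound is trivially true for $\|x\|>\delta$ as well. The truncation inequality for characteristic functions gives
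$$
d_{H(x)}(\lambda)\le\lambda\int_0^{2/\lambda}\big(1-\operatorname{Re}\chi(e^{itx})\big)\,dt\le 2C_0\|x\|/\lambda .
$$
For general $x$, split into real and imaginary parts and take $C=8C_0$. ∎

In particular, $H$ is continuous from the norm to convergence in measure. Putting $u=e^{itx}$ in (1) and differentiating in measure at $t=0$ gives
$$
[H(x),H(y)]=H([x,y]).\tag{2}
$$

### 3.3 A Grothendieck inequality for the generator

Our next goal is to control $H$ by a single state. We measure size by
$$
F(y)=\tau\big(\log(1+y^*y)\big)=\int_0^1\log\big(1+\mu_t(y)^2\big)\,dt .
$$
Since $\int_0^\infty\log(1+a^2/t^2)\,dt=\pi a$, Lemma 3 gives
$$
F(H(x))\le\pi C\|x\|.\tag{3}
$$
We first need a complex convexity property of $F$. For the use of such properties in Grothendieck-type theorems, see Haagerup and Pisier [10].

**Lemma 4.** Let $S,y\in L^0(M)$ with $t\mu_t(S)$ and $t\mu_t(y)$ bounded, and let $\zeta$ be uniform on $\mathbb T$. Then $\mathbb E F(S+\zeta y)\ge F(S)$. Moreover, for every $\lambda>0$,
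$$
\mathbb E F(S+\zeta y)-F(S)\ \ge\ \log(1+\lambda^2/4)\,\big(d_y(\lambda)-2d_S(1)\big).
$$

*Proof.* Put $a=(1+SS^*)^{-1/2}$, $b=(1+S^*S)^{-1/2}$ and $\beta=ayb$. We claim that
$$
\mathbb E F(S+\zeta y)\ge F(S)+F(\beta).\tag{4}
$$

Suppose first that $S$ and $y$ are bounded. Let $\gamma=bS^*yb=S^*\beta$. Then $\gamma^*\gamma+\beta^*\beta=by^*yb$, so for $|\zeta|=1$,
$$
b\big(1+|S+\zeta y|^2\big)b=|1+\zeta\gamma|^2+\beta^*\beta=:Q(\zeta).
$$
The Fuglede–Kadison determinant is multiplicative, so $F(S+\zeta y)-F(S)=\tau(\log Q(\zeta))$.

Define $Q(\zeta)$ by the same formula for all $\zeta\in\mathbb C$. For $\varepsilon>0$, put $Q_\varepsilon=Q+\varepsilon$ and $w=1+\zeta\gamma$. Since $wQ_\varepsilon^{-1}w^*\le1$,
$$
\partial_{\bar\zeta}\partial_\zeta\,\tau(\log Q_\varepsilon)=\tau\big(Q_\varepsilon^{-1}\gamma^*(1-wQ_\varepsilon^{-1}w^*)\gamma\big)\ge0 .
$$
So the mean of $\tau(\log Q_\varepsilon)$ over $\mathbb T$ is at least its value at $0$. The operator $Q$ is invertible on $\mathbb T$ and at $0$, so letting $\varepsilon\to0$ proves (4).

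In general, apply this to $S\,1_{[0,n]}(|S|)$ and $y\,1_{[0,n]}(|y|)$. All the operators in (4) converge in measure, and their singular numbers are $O(1/t)$ uniformly in $n$ and $\zeta$. Dominated convergence gives (4), and with it the first assertion.

For the second, let $P=1_{[0,1]}(|S^*|)$ and $P'=1_{[0,1]}(|S|)$. Then $PyP'=(Pa^{-1})\beta(b^{-1}P')$, and the outer factors have norm at most $\sqrt2$. The support of $y-PyP'$ has trace at most $2d_S(1)$. Hence $d_\beta(\lambda/2)\ge d_y(\lambda)-2d_S(1)$. Finally, $F(\beta)\ge\log(1+\lambda^2/4)\,d_\beta(\lambda/2)$. ∎

Let $\Sigma_\varepsilon=\{x\in A_{sa}:\|x\|\le1,\ F(H(x))\ge\varepsilon\}$. The next proof uses a recursion of Rudin–Shapiro type, as in Fournier [8].

**Lemma 5.** For every $\varepsilon>0$ there is $\delta>0$ such that $\big\|\frac1r\sum_{j=1}^rx_j^2\big\|\ge\delta$ for all $r\ge 1$ and all $x_1,\dots,x_r\in\Sigma_\varepsilon$.

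*Proof.* Call this norm $s$; it is positive. Extend $(x_n)$ periodically. For a large integer $B$, put $m=Br$ and $\eta=(ms)^{-1/2}$. Let $\zeta_1,\dots,\zeta_m$ be independent and uniform on $\mathbb T$. Define $g_0=0$, $h_0=1$ and
$$
\begin{pmatrix}g_n\\h_n\end{pmatrix}=(1+\eta K_n)\begin{pmatrix}g_{n-1}\\h_{n-1}\end{pmatrix},\qquad K_n=\begin{pmatrix}0&\zeta_nx_n\\-\bar\zeta_nx_n&0\end{pmatrix}.
$$

*The recursion stays bounded.* We have $|1+\eta K_n|^2=1+\eta^2x_n^2$. So the product $T$ of these matrices over one period satisfies $T^*T=1+\eta^2\sum_{j\le r}x_j^2+O(\eta^3)$, uniformly in the $\zeta_n$. Thus $\|T\|^2\le1+1/B+O(B^{-3/2})$. There are $B$ periods, and an incomplete period contributes a factor tending to $1$. For $B$ large, it follows that $\|g_n\|,\|h_n\|\le2$ for all $n\le m$.

*The increments are not small.* Put $Y_n=H(x_nh_{n-1})$. For fixed $n$, the increment of $k\mapsto H(x_nh_k)$ at time $k$ is $\bar\zeta_k$ times a function of $\zeta_1,\dots,\zeta_{k-1}$. The first part of Lemma 4 therefore gives $\mathbb EF(Y_n)\ge F(H(x_n))\ge\varepsilon$.

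Let $\lambda=\sqrt{\varepsilon/2}$. Using $\mu_t(Y_n)\le2C/t$ and $\log(1+v^2)\le2\sqrt v$, we get
$$
F(Y_n)\le\lambda^2+\int_0^{d_{Y_n}(\lambda)}2\sqrt{2C/t}\;dt=\frac\varepsilon2+4\sqrt{2C\,d_{Y_n}(\lambda)} .
$$
By Jensen's inequality, $\mathbb E\,d_{Y_n}(\lambda)\ge\theta:=\varepsilon^2/(128C)$.

*Summing the increments.* Let $\kappa=\theta/(8C)$ and $S_n=\kappa H(g_n)$. Then $d_{S_n}(1)\le\theta/4$ by Lemma 3, and $S_n=S_{n-1}+\zeta_n\kappa\eta Y_n$. Apply Lemma 4 conditionally on $\zeta_1,\dots,\zeta_{n-1}$, at the level $\kappa\eta\lambda$, and sum over $n$. With (3), this gives
$$
2\pi C\kappa\ \ge\ \mathbb EF(S_m)\ \ge\ \frac\theta2\,m\log\Big(1+\frac{\kappa^2\lambda^2}{4ms}\Big).
$$
Letting $B\to\infty$ yields $s\ge\theta\kappa\lambda^2/(16\pi C)$, which depends only on $\varepsilon$ and $C$. ∎

**Proposition 6.** There is a state $\varphi$ of $A$ such that $H(x_n)\to0$ in measure for every bounded sequence in $A_{sa}$ with $\varphi(x_n^2)\to0$.

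*Proof.* Fix $\varepsilon$ and take $\delta$ from Lemma 5. The convex hull of $\{x^2:x\in\Sigma_\varepsilon\}$ misses the open convex set of self-adjoint elements with spectrum in $(-\infty,\delta)$. A separating functional is bounded above on the latter set, hence positive. So there is a state $\varphi_\varepsilon$ with $\varphi_\varepsilon(x^2)\ge\delta$ on $\Sigma_\varepsilon$.

Take $\varphi=\sum_{k\ge1}2^{-k}\varphi_{1/k}$. If $\|x_n\|\le1$ and $\varphi(x_n^2)\to0$, then $x_n$ eventually avoids each $\Sigma_{1/k}$. Thus $F(H(x_n))\to0$, which implies convergence in measure. ∎

### 3.4 Extension to the bidual

**Definition 7.** Let $N$ be a von Neumann algebra and $M$ a finite factor. A *generator* is a linear $*$-preserving map $H:N\to L^0(M)$ such that:

- (G1) $[H(x),H(y)]=H([x,y])$ for all $x,y$;
- (G2) $e^{iH(x)}H(y)e^{-iH(x)}=H(e^{ix}ye^{-ix})$ for $x\in N_{sa}$ and $y\in N$;
- (G3) for some normal positive functional $\varphi$, we have $H(x_n)\to0$ whenever $(x_n)$ is bounded in $N_{sa}$ and $\varphi(x_n^2)\to0$;
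- (G4) the unitaries $e^{iH(x)}$, $x\in N_{sa}$, generate $M$.

We write $\Lambda(x)=\tau(e^{iH(x)})$ for $x\in N_{sa}$.

Every unitary $u\in N$ equals $e^{ix}$ for a self-adjoint $x$ with $\|x\|\le\pi$ and $|x|\le\frac\pi2|u-1|$. By (G2) and (G4), the automorphism $\alpha_u=\operatorname{Ad}e^{iH(x)}$ is determined by $\alpha_u(H(y))=H(uyu^*)$, whichever logarithm $x$ is used. So $\alpha$ is an action of $U(N)$ on $M$. It is ergodic, trivial on scalars, and continuous for the strong topology by (G3). By (G2), commuting self-adjoint elements have strongly commuting images under $H$.

**Proposition 8.** The algebra $M_0=\pi(U_0(A))''$ is a factor, and $H$ extends to a generator $A^{**}\to L^0(M_0)$.

*Proof.* By Kaplansky's theorem, each self-adjoint $x\in A^{**}$ is the strong limit of a net $(x_i)$ in $A_{sa}$ with $\|x_i\|\le\|x\|$. By Proposition 6, $H(x_i)$ converges in measure to a limit that depends only on $x$. This defines a linear extension satisfying (G3).

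Products and exponentials are strongly continuous on bounded sets of self-adjoint elements, so (1) and (2) pass to the limit. This gives (G1), (G2) and (G4), and also (1) for $y\in A^{**}$.

For $u\in G$, write $u=e^{ix}$ in $A^{**}$. Then $\pi(u)$ and $e^{iH(x)}\in M_0$ induce the same automorphism of $M_0$. The centre of $M_0$ therefore commutes with $\pi(G)$, and is trivial. ∎

## 4 Generators on II₁ Factors give Power Series

In this section $H:R\to L^0(M)$ is a generator on a II₁ factor $R$ with trace $\sigma$. By (G3), $H$ is continuous on bounded subsets of $R_{sa}$ for the norm $\|\cdot\|_2$.

### 4.1 Charges

**Lemma 9.** There is $c\in\mathbb R$ such that $H(P)-c\,\sigma(P)$ has integer spectrum for every projection $P$.

*Proof.* Since $e^{2\pi iP}=1$, the unitary $e^{2\pi iH(P)}$ is central, hence scalar. Projections of equal trace are unitarily equivalent, so this scalar is a function $\omega$ of $\sigma(P)$. The function $\omega$ is continuous, and $\omega(s+t)=\omega(s)\omega(t)$ for $s+t\le1$. Hence $\omega(t)=e^{2\pi ict}$ for some real $c$. ∎

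The map $H-c\sigma$ is again a generator. We therefore assume $c=0$ until Proposition 17.

A *dyadic set* is a finite union of dyadic intervals of $[0,1)$. Choose commuting projections $P_I\in R$, additive in the dyadic set $I$, with $\sigma(P_I)=|I|$. The operators $W(I)=H(P_I)$ commute. We view them as integer-valued random variables, with probability $\mathbb P$ given by $\tau$, and call $W(I)$ the *charge* of $I$.

The charge is finitely additive. Every permutation of the $2^n$ projections of level $n$ is implemented by a unitary of $R$. Applying $\alpha$, we see that the vector $W_n$ of charges of the intervals of level $n$ is exchangeable.

### 4.2 A stable function

For $f:[0,1]\to\mathbb R_+$ and $t,h_i\ge0$ with $t+\sum h_i\le1$, the *higher-order differences* are
$$
\Delta^kf(t\mid h_1,\dots,h_k)=\sum_{E\subseteq\{1,\dots,k\}}(-1)^{k-|E|}f\Big(t+\sum_{i\in E}h_i\Big).
$$
In the terminology of [4], $f$ is *pre-stable* if they are all non-negative. A continuous pre-stable function is *stable*. We use the half-line case of the extended Bernstein theorem of [4, 15], which is Bernstein's classical result [23, Ch. IV].

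**Theorem 10 (Bernstein).** If $f$ is pre-stable, there are $a_k\ge0$ with $f(t)=\sum_ka_kt^k$ for $0\le t<1$.

Call a dyadic set $I$ *vacant* if $W(J)=0$ for all dyadic $J\subseteq I$. A union is vacant exactly when all its parts are. By exchangeability, the probability that $I$ is vacant depends only on $|I|$. We can thus define, on dyadic rationals,
$$
f(|I|)=\mathbb P(\text{the complement of }I\text{ is vacant}).
$$

**Lemma 11.** The function $f$ extends to a stable function on $[0,1]$ with $f(1)=1$.

*Proof.* For disjoint dyadic sets $I,J_1,\dots,J_k$, inclusion–exclusion gives
$$
\Delta^kf\big(|I|\ \big|\ |J_1|,\dots,|J_k|\big)=\mathbb P\Big(\big(I\cup\textstyle\bigcup_iJ_i\big)^c\text{ is vacant and no }J_i\text{ is vacant}\Big)\ge0.\tag{5}
$$
In particular, $0\le f(t+|J|)-f(t)\le\mathbb P(J\text{ is not vacant})$.

To bound the last probability, form $J'$ by keeping each interval of level $n$ in $J$ independently with probability $\frac12$. If one of these intervals has non-zero charge, then $W(J')\ne0$ with conditional probability at least $\frac12$. Letting $n\to\infty$, we get
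$$
\mathbb P(J\text{ is not vacant})\le2\sup_{|J'|\le|J|}\mathbb P\big(|W(J')|\ge1\big).
$$
By (G3), the right side tends to $0$ with $|J|$. So $f$ is uniformly continuous, and its continuous extension is pre-stable. ∎

### 4.3 The Taylor series of the character

We now read the Taylor coefficients of $f$ along the dyadic partitions. Let $\nu_n$ be the number of non-vacant intervals of level $n$. It is non-decreasing in $n$; call its limit $\nu$. Let $\mathfrak m_n$ be the multiset of non-zero entries of $W_n$.

**Lemma 12.** Almost surely, $\nu$ is finite and the sequence $(\mathfrak m_n)$ is eventually constant.

*Proof.* Write $f(t)=\sum a_kt^k$ by Theorem 10. Continuity at $1$ gives $\sum a_k=1$. With $L=2^n$, equation (5) gives
$$
\mathbb P(\nu_n=k)=\binom Lk\,\Delta^kf\Big(0\ \Big|\ \frac1L,\dots,\frac1L\Big)\ \longrightarrow\ \frac{f^{(k)}(0)}{k!}=a_k .
$$
So $\mathbb P(\nu=k)=a_k$, and $\nu$ is finite almost surely. Once $\nu_n=\nu$, each non-vacant interval has exactly one non-vacant half, which carries its whole charge. ∎

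Denote the eventual value by $\mathfrak m$. So far we have recovered a special case of Kallenberg's description of exchangeable processes [13]. The next lemma uses the non-commutativity of $R$.

**Lemma 13.** Almost surely, every entry of $\mathfrak m$ is $1$ or $-1$.

*Proof.* Fix a level $n$, let $L=2^n$, and for $w\in\mathbb Z^L$ let $E_w\in M$ be the spectral projection of the event $W_n=w$. Suppose that $w_I>w_J$ for two intervals $I,J$. Let $w'$ be obtained by lowering $w_I$ by one and raising $w_J$ by one. We claim that $\tau(E_w)\le\tau(E_{w'})$.

Choose $v\in R$ with $v^*v=P_I$ and $vv^*=P_J$, and put $Y=H(v)$. Applying (G2) to all $x=\sum_Ks_KP_K$ of level $n$ shows that $YE_w=E_{w'}YE_w$. By (G1), $Y^*Y-YY^*=H(P_I)-H(P_J)$, so
$$
E_wY^*YE_w\ge(w_I-w_J)E_w .
$$
The right support of $YE_w$ is therefore $E_w$, and its left support lies under $E_{w'}$. The two supports are equivalent, which proves the claim.

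Let $\mathfrak a$ be a multiset of $k<L$ non-zero integers containing some $b$ with $|b|\ge2$. Let $\mathfrak a'$ be obtained by replacing $b$ with the two entries $\operatorname{sgn}b$ and $b-\operatorname{sgn}b$. Apply the claim to the position of $b$ and a position holding $0$, in the appropriate order. By exchangeability, each arrangement of $\mathfrak a'$ is at least as likely as each arrangement of $\mathfrak a$.

The multiset $\mathfrak a'$ has at least $(L-k)/(k+1)!$ times as many arrangements as $\mathfrak a$. Hence $\mathbb P(\mathfrak m_n=\mathfrak a)\le(k+1)!/(L-k)$, which tends to $0$. There are only countably many $\mathfrak a$. ∎

Let $a_{p,q}$ be the probability that $\mathfrak m$ has $p$ entries $1$ and $q$ entries $-1$.

**Proposition 14.** For all $x\in R_{sa}$,
$$
\Lambda(x)=\sum_{p,q\ge0}a_{p,q}\,\sigma(e^{ix})^p\,\overline{\sigma(e^{ix})}^{\,q}.
$$

*Proof.* Suppose first that $x$ is a real combination of the $P_I$. For large $n$, write $x=\sum s_IP_I$ at level $n$, so that $H(x)=\sum s_IW(I)$.

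Given $\mathfrak m_n$, its $k\le\nu$ entries occupy distinct intervals chosen uniformly at random. Independent uniform choices would be distinct with probability at least $1-k^22^{-n}$. So the conditional expectation of $e^{iH(x)}$ differs from $\prod_{b\in\mathfrak m_n}\sigma(e^{ibx})$ by at most $2k^22^{-n}$. Lemmas 12 and 13 and dominated convergence give the formula.

Both sides are invariant under unitary conjugation and $\|\cdot\|_2$-continuous on bounded sets. Every self-adjoint element is a bounded $\|\cdot\|_2$-limit of unitary conjugates of such $x$. ∎

### 4.4 The series has a single term

Call an action of $U(R)$ on a finite factor *admissible* if it is ergodic, trivial on scalars, and continuous for the strong topology.

**Lemma 15.** A tensor product of admissible actions is admissible.

*Proof.* We first show that every finite-dimensional invariant subspace of the $L^2$-space of an admissible action consists of fixed vectors. Let $d$ be its dimension. Every copy of $SU(n)$ with $n^2-1>d^2$ acts trivially on it, because $\mathfrak{su}(n)$ is simple. A unitary with finite spectrum and spectral projections of dyadic trace lies in a unital copy of $M_n(\mathbb C)$ with $n$ arbitrarily large. There it is a scalar times an element of $SU(n)$. Such unitaries are strongly dense in $U(R)$, which proves the assertion.

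A fixed vector in the tensor product of two $L^2$-spaces is a Hilbert–Schmidt intertwiner. Its singular subspaces are finite-dimensional and invariant, hence consist of scalars. So the vector is a multiple of $1\otimes1$. ∎

**Lemma 16.** Only one $a_{p,q}$ is non-zero.

*Proof.* Up to a scalar, $e^{iH(x)}$ depends only on $u=e^{ix}$ and is multiplicative in $u$, since it implements $\alpha_u$. So $u\mapsto e^{iH(x)}\otimes\overline{e^{iH(x)}}$ is a representation of $U(R)$ in $M\bar\otimes\overline M$. It implements $\alpha\otimes\bar\alpha$, which is ergodic by Lemma 15, so it generates a factor. Its character
$$
|\Lambda(x)|^2=\sum a_{p,q}\,a_{p',q'}\,\sigma(u)^{p+q'}\,\overline{\sigma(u)}^{\,q+p'}
$$
is therefore indecomposable.

Thus all the characters $\sigma^{p+q'}\bar\sigma^{q+p'}$ occurring with positive weight coincide. As $\sigma(u)$ ranges over the unit disc, their exponents coincide. If $a_{p,q}$ and $a_{p',q'}$ are positive, this gives $(p+q',q+p')=(p+q,q+p)$, so $(p',q')=(p,q)$. ∎

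Restoring the constant of Lemma 9, we obtain the result of this section.

**Proposition 17.** For every generator on a II₁ factor, there are $c\in\mathbb R$ and integers $p,q\ge0$ such that $\Lambda(x)=e^{ic\sigma(x)}\,\sigma(e^{ix})^p\,\overline{\sigma(e^{ix})}^{\,q}$.

## 5 Indecomposable Characters are Products of Traces

We return to the character $\chi$ of Section 3, and to the generator $H:N\to L^0(M_0)$ on $N=A^{**}$ given by Proposition 8.

### 5.1 Finitely many factors contribute

For a central projection $z$ of $N$, let $M_z$ be generated by the $e^{iH(x)}$ with $x\in(zN)_{sa}$. The algebras $M_z$ and $M_{1-z}$ commute and generate $M_0$. So $M_z$ is a factor, and $H$ restricts to a generator $zN\to L^0(M_z)$. Call $z$ *active* if $M_z\ne\mathbb C$.

**Lemma 18.** There is a decomposition $1=z_0+z_1+\dots+z_k$ into central projections such that $z_0$ is inactive and $z_1N,\dots,z_kN$ are finite factors.

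*Proof.* Let $z$ be active, and choose a unitary $v\in M_z$ of trace zero. By Lemma 2, some $u\in U(zN)$ satisfies $\operatorname{Re}\tau(v^*\alpha_u(v))\le\frac12$, that is, $\|\alpha_u(v)-v\|_2\ge1$. Hence $\|e^{iH(x)}-1\|_2\ge\frac12$ for some $x\in(zN)_{sa}$ with $\|x\|\le\pi$. Since $\varphi(x^2)\le\pi^2\varphi(z)$, condition (G3) gives a constant $\varepsilon_0>0$ with $\varphi(z)\ge\varepsilon_0$ for all active $z$.

The inactive projections form a directed set, and their supremum $z_0$ is inactive by (G3). Every non-zero central projection under $1-z_0$ is active, so has $\varphi$-value at least $\varepsilon_0$. Thus $1-z_0$ is a finite sum of minimal central projections $z_1,\dots,z_k$, all active.

Suppose that some $z_jN$ is infinite. In an infinite factor, each projection is a sum of at most two projections $P$ with the following property: $P$ is the first term of an infinite sequence $(P_n)$ of orthogonal equivalent projections. Orthogonal equivalent projections are unitarily equivalent, so the $H(P_n)$ all have the same distribution. Since $\varphi(P_n)\to0$, we get $H(P)=0$. Projections span a norm-dense subspace, so $H$ vanishes on $z_jN$. This contradicts the activity of $z_j$. ∎

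Proposition 17 handles the summands of type II₁. The remaining ones are matrix algebras.

**Lemma 19.** For a generator on $M_n(\mathbb C)$, there are $c\in\mathbb R$ and an irreducible representation $V$ of $U(n)$ such that $\Lambda(x)=e^{ic\operatorname{tr}x}\operatorname{tr}V(e^{ix})$.

*Proof.* Let $(x_a)$ be an orthonormal basis of the self-adjoint matrices. The operator $\sum_aH(x_a)^2$ is fixed by $\alpha$, hence scalar. So $H$ takes bounded values, and $H(1)$ is scalar as well. By (G1), $H$ integrates to a representation of $SU(n)$. This representation generates a factor, so it is a multiple of an irreducible one, which extends to a representation $V$ of $U(n)$. ∎

**Proposition 20.** There are a monomial $\chi_0$ and a bounded hermitian tracial functional $\ell$ on $A$ such that
$$
\chi(e^{ix})=e^{i\ell(x)}\chi_0(e^{ix})\qquad(x\in A_{sa}).
$$

*Proof.* On $z_0N$ the map $H$ is scalar-valued. It is bounded by (G3) and tracial by (G1).

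The trace of a finite factor is unique, so $\tau$ is multiplicative across the commuting factors $M_{z_j}$. Hence $\chi(e^{ix})=\prod_{j=0}^k\Lambda(z_jx)$. Apply Proposition 17 or Lemma 19 to each $j\ge1$, and collect the linear terms in $\ell$.

The maps $A\to z_jN$, $j\ge1$, have weakly dense range and are mutually disjoint. They therefore give inequivalent irreducible representations $\rho_k$ and distinct extremal traces $\sigma_j$, as Definition 1 requires. ∎

### 5.2 From exponentials to the whole group

**Lemma 21.** There is a determinant $D$ with $D(e^{ix})=e^{i\ell(x)}$ and $\chi=D\chi_0$ on $U_0(A)$. Moreover, $\pi$ is norm-continuous.

*Proof.* By Proposition 20, $H(x)$ has the same distribution as $\ell(x)$ plus the generator of $t\mapsto\pi_0(e^{itx})$. Hence $\|H(x)\|\le C'\|x\|$ on $A_{sa}$ for some constant $C'$, and $\pi$ is norm-continuous.

Fix $x_1,\dots,x_n\in A_{sa}$, and put $u(t)=e^{it_1x_1}\cdots e^{it_nx_n}$ for $t\in\mathbb R^n$. For small $t$, the Campbell–Hausdorff formula gives $u(t)=e^{iy}$, where $y-\sum t_jx_j$ is a norm-convergent sum of commutators. As $\ell$ is tracial, we obtain
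$$
\chi(u(t))=e^{i\sum t_j\ell(x_j)}\chi_0(u(t))
$$
for small $t$. Both sides are real-analytic on $\mathbb R^n$, so the identity holds for all $t$.

In particular, $e^{ix_1}\cdots e^{ix_n}=1$ implies $e^{i\sum\ell(x_j)}=1$. So $D(e^{ix_1}\cdots e^{ix_n})=e^{i\sum\ell(x_j)}$ is a well-defined continuous homomorphism, and $\chi=D\chi_0$. ∎

### 5.3 Monomials are indecomposable

**Lemma 22.** For every monomial, $\pi_0(U_0(A))''$ is a factor containing $\pi_0(U(A))$.

*Proof.* The $\rho_k$ and the GNS representations of the $\sigma_j$ are mutually disjoint factor representations. So $A$ has weakly dense image in $\mathcal R=\bigoplus_kM_{n_k}(\mathbb C)\oplus\bigoplus_jR_j$. By Kaplansky's theorem applied to logarithms, the image of $U_0(A)$ is strongly dense in $U(\mathcal R)=\prod U(n_k)\times\prod U(R_j)$.

The representation $\pi_0$ extends strongly continuously to this product. It thus generates the tensor product of the algebras generated by the individual groups. The group $U(n_k)$ generates a full matrix algebra. The group $U(R_j)$ acts ergodically on $R_j^{\bar\otimes p_j}\bar\otimes\overline{R_j}^{\bar\otimes q_j}$ by Lemma 15, so it generates a factor too. ∎

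Multiplying a representation by a determinant does not change the algebra it generates. Proposition 20 and Lemmas 21 and 22 now give our main result.

**Theorem 23.** Let $A$ be a unital C\*-algebra. The indecomposable characters of $U_0(A)$ are exactly the products $D\chi_0$ of a determinant and a monomial. Their GNS representations are norm-continuous.

**Corollary 24.** Suppose that $A$ has no non-zero finite-dimensional representation, for instance that $A$ is simple and infinite-dimensional. The indecomposable characters of $U_0(A)$ are the functions
$$
u\longmapsto D(u)\,\sigma_1(u)\cdots\sigma_p(u)\,\overline{\sigma'_1(u)}\cdots\overline{\sigma'_q(u)},
$$
where $D$ is a determinant and the $\sigma_i,\sigma'_j$ are extremal tracial states, with repetitions allowed.

**Example 25.** Let $A$ be the Jiang–Su algebra [12], or $C^*_r(\mathbb F_n)$ with $n\ge2$ [17, 19]. Then $A$ is simple and has a unique tracial state $\sigma$, whose range on $K_0(A)$ is $\mathbb Z$. The de la Harpe–Skandalis construction [11] therefore gives a determinant with $\det(e^{ix})=e^{i\sigma(x)}$.

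The Jordan parts of a hermitian tracial functional are tracial. So the functional $\ell$ of Lemma 21 is $m\sigma$ for some real $m$, and $x=2\pi$ shows that $m$ is an integer. The indecomposable characters of $U_0(A)$ are thus $\det^m\sigma^p\bar\sigma^q$, with $m\in\mathbb Z$ and $p,q\ge0$.

## 6 Adding the Other Connected Components

The whole group $U(A)$ contributes only a projective representation of the discrete group $U(A)/U_0(A)$.

**Theorem 26.** The indecomposable characters of $U(A)$ are exactly the products $\psi\chi_0$, where $\chi_0$ is a monomial and $\psi$ is an indecomposable character of $U(A)$ of modulus one on $U_0(A)$.

*Proof.* Let $\chi=\tau\circ\pi$ be indecomposable on $G=U(A)$. Sections 3 and 5 give $\chi=D\chi_0$ on $U_0(A)$. We may therefore identify $M_0$ with $\pi_0(U_0(A))''$ in such a way that $\pi=D\pi_0$ on $U_0(A)$. By Lemma 22, $\pi_0(u)\in M_0$ for all $u\in U(A)$.

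Since $\ell$ is tracial, $D$ is invariant under conjugation by $U(A)$. So $\pi(u)$ and $\pi_0(u)$ induce the same automorphism of $M_0$, and $\pi_1(u)=\pi_0(u)^*\pi(u)$ commutes with $M_0$. It follows that $\pi_1$ is a representation, scalar on $U_0(A)$.

The algebras $\pi_1(U(A))''$ and $M_0$ commute and generate $M$, so both are factors. Hence $\chi=\psi\chi_0$, where $\psi=\tau\circ\pi_1$ has the stated properties.

Conversely, let $\psi$ be as stated. Its GNS representation $\pi_1$ is scalar on $U_0(A)$. The algebra generated by $\pi_1\otimes\pi_0$ then contains $1\otimes\pi_0(U_0(A))''$. By Lemma 22 it also contains $\pi_1(U(A))\otimes1$. It is thus a tensor product of two factors. ∎

## 7 Conclusion

For any unital C\*-algebra, the continuous finite factor representations of the connected unitary group are built from traces, matrix quotients and determinants. The finiteness of the products has two sources. The Grothendieck inequality leaves only finitely many factors of the bidual, and Bernstein's theorem leaves only finitely many charges in each II₁ factor.

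Continuity for the operator norm is essential in Lemma 3. Our theorem therefore does not cover finer topologies, such as the inductive limit topologies of [6, 22], where other characters occur. We also have not treated the integral decomposition of a general character into indecomposable ones. It would be interesting to know whether a stable function on the cone of unbounded traces can describe the characters for those finer topologies.
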